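\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cW}{\mathcal W}
\newcommand{\mt}{\widetilde M}
\newcommand{\ft}{\widetilde f}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\rot}{rot}

\title[Minimality of strong foliations]{Minimality of strong foliations for conservative partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
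We study the strong stable and unstable foliations of volume preserving $C^2$ partially hyperbolic diffeomorphisms with one-dimensional center. In dimension $3$, we show that both foliations are minimal for every accessible such diffeomorphism when the fundamental group is virtually solvable, and for every such discretized Anosov flow when it is not. In any dimension, they are minimal for all volume preserving $C^2$ diffeomorphisms that are $C^1$-close to the time-one map of a volume preserving Anosov flow whose strong foliations are not jointly integrable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold. We call a diffeomorphism $f\colon M\to M$ \emph{partially hyperbolic} if there is a continuous invariant splitting into nonzero bundles
\[ TM=E^s\oplus E^c\oplus E^u \]
and an $n>0$ such that unit vectors $v^\sigma\in E^\sigma$ based at a common point satisfy
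\[ \|Df^nv^s\|<\min\{1,\|Df^nv^c\|\}\le \max\{1,\|Df^nv^c\|\}<\|Df^nv^u\|. \]
In this article $E^c$ is always one-dimensional, and \emph{conservative} means that $f$ is $C^2$ and preserves a smooth volume. The bundles $E^s$ and $E^u$ are tangent to the \emph{strong foliations} $\cW^s$ and $\cW^u$. Our subject is whether these are \emph{minimal}, that is, whether every leaf is dense.

The model case is the time-one map of the geodesic flow of a closed hyperbolic surface. Its strong leaves are horocycles, and their density is Hedlund's theorem. This extends to Anosov flows.

\begin{theorem}[Plante \cite{Pla}]\label{t.plante}
Both strong foliations of a transitive Anosov flow are minimal, unless the flow is a suspension with constant return time.
\end{theorem}

The proof rests on the fact that the flow slides strong leaves onto strong leaves. A diffeomorphism has no such symmetry, and the conclusion can fail even for a \emph{discretized Anosov flow}. By this we mean a partially hyperbolic diffeomorphism $f(x)=\Psi_{\tau(x)}(x)$, where $\Psi$ is a topological Anosov flow tangent to $E^c$ and $\tau$ is positive and continuous. Indeed, Bonatti and Guelman \cite{BG} discretize transitive flows so as to create a proper attractor.

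A conservative diffeomorphism has no proper attractor. If it is also \emph{accessible}, meaning that any two points are joined by a chain of strong leaves, then it is ergodic \cite{BW,HHU}. This does not rule out a closed union of unstable leaves of zero volume. To our knowledge, minimality was open even for conservative diffeomorphisms that are $C^1$-close to the model case; see \cite{NR} for the problem of stable minimality. The known results mostly either assume some expansion along the center \cite{PuSa,ACW}, or hold after a $C^1$ perturbation \cite{BDU,CP}. Here is a recent result of the second kind.

\begin{theorem}[{Crovisier--Potrie \cite[Corollary D]{CP}}]
Among $C^1$ partially hyperbolic diffeomorphisms of $\T^3$ isotopic to an Anosov automorphism, there is an open and dense set for which both strong foliations are minimal.
\end{theorem}

We show that in the conservative setting neither a perturbation nor a hypothesis on the center is needed. The next two theorems cover the three classical families in dimension $3$: diffeomorphisms derived from Anosov, skew products, and discretized Anosov flows.

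\begin{thmintro}\label{t.A}
Let $f$ be a conservative partially hyperbolic diffeomorphism of a closed $3$-manifold with virtually solvable fundamental group. If $f$ is accessible, then $\cW^s$ and $\cW^u$ are minimal.
\end{thmintro}

The product of an Anosov map of $\T^2$ with a rotation shows that accessibility cannot be dropped. It is not needed as a hypothesis in the following.

\begin{thmintro}\label{t.B}
Let $f\colon M\to M$ be a conservative partially hyperbolic diffeomorphism with an iterate that is a discretized Anosov flow. Suppose that either
\begin{enumerate}[label=\rm(\roman*)]
\item $\dim M=3$ and $\pi_1(M)$ is not virtually solvable, or
\item the flow is orbit equivalent to the geodesic flow of a closed negatively curved manifold, of any dimension.
\end{enumerate}
Then $\cW^s$ and $\cW^u$ are minimal.
\end{thmintro}

For arbitrary Anosov flows we have a local statement.

\begin{thmintro}\label{t.C}
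Let $f_0$ be the time-one map of a smooth volume preserving Anosov flow whose strong foliations are not jointly integrable. Then $\cW^s$ and $\cW^u$ are minimal for every conservative diffeomorphism in a $C^1$-neighborhood of $f_0$.
\end{thmintro}

Barthelm\'e, Fenley, Frankel and Potrie \cite[Theorems A and B]{BFFP2} proved that in the first two cases below some iterate is a discretized Anosov flow. Accessibility is $C^1$-open and $C^r$-dense among conservative partially hyperbolic diffeomorphisms with one-dimensional center \cite{HHU}. Theorems \ref{t.A} and \ref{t.B} therefore give:

\begin{corollary}
In dimension $3$, both strong foliations are minimal for
\begin{enumerate}[label=\rm(\roman*)]
\item every conservative partially hyperbolic diffeomorphism of a Seifert fibered manifold that is homotopic to the identity;
\item every conservative, dynamically coherent, partially hyperbolic diffeomorphism of a hyperbolic manifold;
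\item a $C^1$-open and $C^r$-dense set of conservative $C^r$ partially hyperbolic diffeomorphisms, $2\le r\le\infty$, of any manifold with virtually solvable fundamental group.
\end{enumerate}
\end{corollary}

\section{Outline and discussion}

We say that $f$ is \emph{dynamically coherent} if it preserves foliations $\cW^{cs}$ and $\cW^{cu}$ tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. They intersect in the center foliation $\cW^c$.

\medskip
\noindent\fbox{\begin{minipage}{.96\textwidth}
\textbf{Convention:} Unless stated otherwise, $f$ is conservative, partially hyperbolic and dynamically coherent, and it preserves an orientation of $E^c$.
\end{minipage}}
\medskip

In each of our theorems this holds after passing to an iterate and a finite cover, and minimality in a cover implies minimality in the base. We write $\Phi$ for the unit speed flow along $\cW^c$. Since the hypotheses also hold for $f^{-1}$, we only discuss $\cW^u$.

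A \emph{$u$-lamination} is a nonempty compact union of unstable leaves. A \emph{minimal set} is a $u$-lamination that contains no smaller one. Neither is assumed to be $f$-invariant.

\subsection{Crossings}
Two unstable leaves cross if, seen along the stable foliation, one passes from below the other to above it.

\begin{definition}\label{d.crossing}
A \emph{crossing} consists of two continuous paths $x(t),y(t)$, $t\in[0,1]$, each within an unstable leaf, and a continuous \emph{offset} $\Delta\colon[0,1]\to\R$, such that
\begin{enumerate}[label=(\roman*)]
\item $y(t)$ and $\Phi_{\Delta(t)}(x(t))$ lie in a common stable leaf, at a distance in that leaf which is bounded in $t$, and
\item $\Delta(0)<0<\Delta(1)$.
\end{enumerate}
A $u$-lamination \emph{has a crossing} if it contains both paths of some crossing.
\end{definition}

Sections \ref{s.crossings}--\ref{s.criterion} prove the following criterion, in any dimension.

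\begin{theorem}\label{t.criterion}
If every $f$-invariant $u$-lamination has a crossing, then $\cW^u$ is minimal.
\end{theorem}

In \S\ref{s.crossings} we reduce to the case of an invariant minimal set $\Lambda$. In \S\ref{s.center} we use the invariant volume to obtain a dichotomy:
\begin{itemize}
\item[$(\star)$] Either $\Lambda$ is a union of stable leaves, or every unit unstable disc in $\Lambda$ contains a point along whose forward orbit the center is uniformly expanded.
\end{itemize}
In \S\ref{s.criterion} we see that in both cases a crossing forces $\Lambda$ to contain a center arc, and hence to be all of $M$.

\subsection{Surfaces that do not cross}
It remains to find crossings in an unknown lamination. Here we take up the central idea of \cite{BFFP2}. Surfaces that may merge but do not cross are ordered as if they were leaves of a foliation, and the action of deck transformations and lifts of $f$ on this order is very constrained. In \cite{BFFP2} the surfaces are the leaves of Burago and Ivanov's branching foliations. Ours are the \emph{sheets} obtained by saturating a lifted unstable leaf by stable leaves. When $\pi_1(M)$ is virtually solvable we will have:
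\begin{itemize}
\item[$(\star\star)$] If an invariant $u$-lamination has no crossing, then its sheets are totally ordered, and the order is preserved by deck transformations and by lifts of $f$.
\end{itemize}
In \S\ref{s.sheets} we show that such an order is incompatible with accessibility. In the setting of Theorem \ref{t.B}, treated in \S\ref{s.daf}, no order can exist because some deck transformation raises one part of a sheet and lowers another.

\subsection{The remaining cases}
Our results do not cover all of dimension $3$. They omit the anomalous examples of \cite{BGHP} and the double translations of \cite{BFFP2} in hyperbolic manifolds. There, dynamical coherence may fail, and we have no analogue of Lemma \ref{l.complete}.

\begin{question}
Are the strong foliations of every accessible conservative partially hyperbolic diffeomorphism of a $3$-manifold minimal?
\end{question}

The classification in \cite{FP25} reduces this to the case of collapsed Anosov flows.

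\subsection{Remarks and references}
Several of our ingredients come from earlier work.
\begin{enumerate}
\item Crossing is a form of the \emph{$s$-transversality} of Avila, Crovisier and Wilkinson \cite{ACW}, and the second alternative in $(\star)$ is the property SH of Pujals and Sambarino \cite{PuSa}. That the two together produce a center unstable disc is a theorem of \cite{ACW}. Proposition \ref{p.arc} is a version of it, which we prove in the form needed here. Minimality for Anosov diffeomorphisms of $\T^3$ with expanding center is announced in \cite{ACW} as joint work with Eskin, Potrie and Zhang.
\item The proof of $(\star)$ applies the entropy formula in both time directions. Compare \cite{Yan}.
\item Guelman and Martinchich \cite{GM} proved uniqueness of the minimal unstable lamination for discretizations of transitive flows that are not suspensions. By \cite{BG}, that lamination can be proper.
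\item Oppositely oriented periodic orbits were used by Fenley and Potrie \cite{FP} to prove accessibility. The ordering of integer translates in \S\ref{ss.DA} is familiar from Aubry--Mather theory.
\end{enumerate}
What we add is that $(\star)$ removes any hypothesis on the center, and that the topology of $M$ supplies the crossings for every diffeomorphism in the families above.

\section{Crossings and minimal sets}\label{s.crossings}

\subsection{Notation}
Let $\varphi=\log\|Df|_{E^c}\|$ and $S_n=\sum_{j<n}\varphi\circ f^j$. We use an adapted metric \cite{Gou}, so that for some $\lambda<1$ and all unit vectors,
\[ \|Dfv^s\|\le\lambda\min\{1,e^\varphi\},\qquad \|Dfv^u\|\ge\lambda^{-1}\max\{1,e^\varphi\}. \]
Put $B=e^{\max|\varphi|}$. We write $\cW^\sigma_R(x)$ for the closed ball of radius $R$ in a leaf, and $|I|$ for the length of a center arc. Arcs are compact and not reduced to a point.

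Since $f$ is $C^2$, the function $\varphi$ is $\alpha$-H\"older for some $\alpha>0$. So there is a constant $C_0$ with two properties. First, if $J\subset I$ are center arcs and $x\in I$, then
\begin{equation}\label{e.dist}
\Big|\log\frac{|f^nJ|}{|J|}-S_n(x)\Big|\le C_0D_n(I),\qquad\text{where } D_n(I)=\sum_{j<n}|f^jI|^\alpha .
\end{equation}
Second,
\begin{equation}\label{e.udist}
|S_n(x)-S_n(x')|\le C_0\qquad\text{whenever } f^nx'\in\cW^u_1(f^nx).
\end{equation}
For nearby points $x,y$, local product structure defines the points
\[ [y,x]=\cW^u_\loc(y)\cap\cW^{cs}_\loc(x),\qquad \pi_x(y)=\cW^s_\loc([y,x])\cap\cW^c_\loc(x), \]
which depend continuously on $x$ and $y$.

\begin{lemma}\label{l.interior}
If a compact $f$-invariant set $X$ contains an open subset $D$ of a center unstable leaf, then $D$ lies in the interior of $X$.
\end{lemma}
\begin{proof}
The stable leaves through $D$ fill an open set, in which every forward orbit approaches $X$. Recurrent points of this open set therefore lie in $X$. They are dense by Poincar\'e recurrence.
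\end{proof}

\subsection{Crossings persist}

\begin{lemma}\label{l.robust}
Let $\Lambda$ be an $f$-invariant $u$-lamination with a crossing. There are open sets $V,V'\subset M$, both meeting $\Lambda$, and $R,\kappa>0$ such that for all $p\in V$ and $q\in V'$ there is a crossing with
\[ x(t)\in\cW^u_R(p),\qquad y(t)\in\cW^u(q)\cap\cW^s_R\big(\Phi_{\Delta(t)}(x(t))\big),\qquad \Delta(0)<-\kappa,\quad\Delta(1)>\kappa. \]
In particular, $\cW^u(p)$ and $\cW^u(q)$ are joined by a stable path of length at most $R$.
\end{lemma}
\begin{proof}
The image of a crossing under $f$ is a crossing. So $\Lambda$ has a crossing $(x,y,\Delta)$ in which the stable distances are as small as we like. Restricting to a subinterval, we may also assume that $|\Delta|\le2\kappa$, $\Delta(0)=-2\kappa$ and $\Delta(1)=2\kappa$, with $\kappa$ small. Then $x(t)$ and $y(t)$ are close, and $\pi_{x(t)}(y(t))=\Phi_{\Delta(t)}(x(t))$.

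Let $p$ and $q$ be close to $x(0)$ and $y(0)$. Following fixed finite chains of foliation boxes, we obtain paths $x'$ in $\cW^u(p)$ and $y'$ in $\cW^u(q)$ that start at $p$ and $q$ and are uniformly close to $x$ and $y$. The paths $x'(t)$ and $[y'(t),x'(t)]$ form a crossing whose offset is uniformly close to $\Delta$. For the last assertion, take a zero of this offset.
\end{proof}

\subsection{Minimal sets are periodic}

\begin{proposition}\label{p.periodic}
Suppose that every $f$-invariant $u$-lamination has a crossing. Then every minimal set $\Lambda$ is invariant under a positive iterate of $f$, and has a crossing.
\end{proposition}
\begin{proof}
The set $\bigcap_N\overline{\bigcup_{n\ge N}f^{-n}\Lambda}$ is an $f$-invariant $u$-lamination. Inside it, choose $\Lambda'$ minimal among $f$-invariant $u$-laminations. Let $V,V',R$ be given by Lemma \ref{l.robust} for $\Lambda'$.

For $x\in\Lambda'$, the set $\bigcap_N\overline{\bigcup_{j\ge N}f^j\cW^u(x)}$ is an $f$-invariant $u$-lamination in $\Lambda'$, so it equals $\Lambda'$. Hence there are $0\le i<j$ such that $f^i\cW^u(x)$ meets $V$ and $f^j\cW^u(x)$ meets $V'$. This is an open condition on $x\in M$, so finitely many pairs $(i,j)$ serve for a whole neighborhood of $\Lambda'$.

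The set $f^{-n}\Lambda$ meets this neighborhood for infinitely many $n>0$. So, for a fixed pair $i<j$ and infinitely many $n$, the sets $f^{i-n}\Lambda$ and $f^{j-n}\Lambda$ are joined by a stable path of length at most $R$. Thus $d(f^i\Lambda,f^j\Lambda)\le R\lambda^n$ for these $n$. The two minimal sets therefore intersect, and so coincide. Hence $f^k\Lambda=\Lambda$ for $k=j-i$.

By hypothesis there is a crossing between two of the sets $\Lambda,\dots,f^{k-1}\Lambda$. These two are compact, $f^k$-invariant and joined by a stable path, so they intersect and coincide. An iterate of this crossing lies in $\Lambda$.
\end{proof}

\section{Center dynamics in minimal sets}\label{s.center}

In this section and the next, $\Lambda$ is a minimal set with $f(\Lambda)=\Lambda$. The precise form of $(\star)$ is the following.

\begin{proposition}\label{p.dichotomy}
Either $\Lambda$ is a union of stable leaves, or there are $c,C_1>0$ such that for every $x\in\Lambda$ the disc $\cW^u_1(x)$ contains a point $w$ with
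\begin{equation}\label{e.exp}
S_j(w)-S_i(w)\ge c(j-i)-C_1\qquad\text{for all }0\le i\le j.
\end{equation}
\end{proposition}

We call a point of $\Lambda$ that satisfies \eqref{e.exp} an \emph{expanding point}.

A \emph{Gibbs $u$-state} is an invariant probability whose conditional measures on unstable leaves are absolutely continuous. We use the following results on $C^2$ diffeomorphisms.
\begin{enumerate}[label=(\alph*)]
\item If $m_D$ is normalized volume on an unstable disc, then every limit of $\frac1n\sum_{j<n}f^j_*m_D$ is a Gibbs $u$-state. Almost every ergodic component of a Gibbs $u$-state is again one, and the support of a Gibbs $u$-state is a $u$-lamination. See \cite{PeSi} and \cite[Chapter 11]{BDV}.
\item The entropy of an ergodic measure equals the sum of its positive Lyapunov exponents if and only if its conditional measures on Pesin unstable manifolds are absolutely continuous. In that case their densities are positive, so the support contains the Pesin unstable manifold of almost every point. See \cite{LS,LY}.
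\end{enumerate}

\begin{proof}[Proof of Proposition \ref{p.dichotomy}]
\textbf{Case 1.} Suppose that for some $x\in\Lambda$ the functions $S_n$, $n\geq1$, are uniformly bounded above on $\cW^u_{1/4}(x)$.

By (a), $\Lambda$ carries a Gibbs $u$-state $\nu$ with $\int\varphi\,d\nu\le0$, and we may take it to be ergodic. Its support is $\Lambda$, by minimality. As the center exponent is not positive, the Pesin unstable manifolds of $\nu$ are leaves of $\cW^u$. By (b), its entropy is the sum of its positive exponents.

Since $f$ preserves a volume, the exponents of $\nu$ add up to zero. So the entropy of $\nu$ is also the sum of its positive exponents for $f^{-1}$. By (b) applied to $f^{-1}$, the set $\Lambda$ contains the Pesin stable manifold of $\nu$-almost every point, and hence its leaf of $\cW^s$. These points are dense in $\Lambda$, so $\Lambda$ is a union of stable leaves.

\smallskip
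\textbf{Case 2.} Otherwise, for each $x\in\Lambda$ there are $y\in\cW^u_{1/4}(x)$ and $n$ with
\[ S_n(y)>C_0+1\qquad\text{and}\qquad\lambda^n\le1/2. \]
If we allow $y\in\cW^u_{1/2}(x)$, then by compactness we can take $n\le N$, with $N$ independent of $x$.

Start with $x_0=x$. Given $x_i$, choose $y_i$ and $n_i$ in this way, and put $x_{i+1}=f^{n_i}y_i$. Then
\[ f^{-n_i}\cW^u_1(x_{i+1})\subset\cW^u_{1/2}(y_i)\subset\cW^u_1(x_i). \]
So there is $w\in\cW^u_1(x)$ such that $w_i=f^{n_0+\dots+n_{i-1}}w$ lies in $\cW^u_1(x_i)$ for all $i$. By \eqref{e.udist}, $S_{n_i}(w_i)\ge1$. Since $n_i\le N$, this gives \eqref{e.exp} with $c=1/N$ and a uniform $C_1$.
\end{proof}

\begin{lemma}\label{l.grow}
There are $\rho_0,C_2>0$ with the following property. If a center arc $I$ contains an expanding point and $|I|<\rho\le\rho_0$, then for some $n$,
\[ \rho\le|f^nI|\le B\rho\qquad\text{and}\qquad D_n(I)\le C_2\rho^\alpha. \]
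\end{lemma}
\begin{proof}
Choose $\rho_0$ so that $\varphi$ varies by at most $c/2$ on arcs of length $\rho_0$. Up to the first time at which the length reaches $\rho$, we have $|f^jI|\ge e^{c(j-i)/2-C_1}|f^iI|$ for $i\le j$. So there is such a first time $n$, and $D_n(I)$ is bounded by a geometric series.
\end{proof}

\section{Crossing implies minimality}\label{s.criterion}

The main step towards Theorem \ref{t.criterion} is the following.

\begin{proposition}\label{p.arc}
If $\Lambda$ has a crossing, then it contains a center arc.
\end{proposition}

In \S\ref{ss.shapes} and \S\ref{ss.add} we assume the second alternative of Proposition \ref{p.dichotomy}.

\subsection{Shapes}\label{ss.shapes}
A \emph{marked arc} is a center arc with finitely many marked points, which include its endpoints. Its \emph{shape} is the set of their positions when the arc is parametrized positively by $[0,1]$ at constant speed. We compare shapes of the same cardinality as increasing tuples. By \eqref{e.dist}, the map $f^n$ changes the shape of a marked arc $I$ by $O(D_n(I))$.

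A finite set $P\subset[0,1]$ containing $0$ and $1$ \emph{occurs} if there are marked arcs, with all marked points in $\Lambda$, whose lengths tend to $0$ and whose shapes tend to $P$. The next lemma says that it is enough to see $P$ in a stable projection of $\Lambda$.

\begin{lemma}\label{l.magnify}
Let $I_m$ be marked arcs whose lengths tend to $0$ and whose shapes tend to $P$. Suppose that their initial points lie in $\Lambda$ and that, for some fixed $R$, all their marked points lie in $\cW^s_R(\Lambda)$. Then $P$ occurs.
\end{lemma}
\begin{proof}
Fix a small $\eta>0$, and then a small $\rho\in(0,\rho_0)$. We will find a marked arc of length at most $B\rho$, with marked points in $\Lambda$, whose shape is within
\begin{equation}\label{e.error}
C\eta+C(\eta)\rho^{\alpha/2}
\end{equation}
of $P$. Here $C$ depends on neither $\eta$ nor $\rho$, and $C(\eta)$ does not depend on $\rho$. This proves the lemma.

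We drop the index $m$; all limits below are as $m\to\infty$. Let $x$ be the initial point of $I$. For each marked point $b$ choose a \emph{partner} in $\Lambda\cap\cW^s_R(b)$, with $x$ as its own partner. Let $\delta_j=|f^jI|$. Let $\sigma_j\le R\lambda^j$ be the largest stable distance between the $j$-th iterates of a marked point and of its partner. Let $n$ be the first integer for which either
\begin{enumerate}[label=(\arabic*)]
\item $\delta_n\ge\rho$, or
\item $\sigma_k+\lambda^{n-k}\le\eta\delta_k$ for some $0\le k\le n$.
\end{enumerate}
It exists because $\inf_k\sigma_k/\delta_k=0$, by Lemma \ref{l.domination}. For $j<n$ we have both $\delta_j<\rho$ and $\eta\delta_j<R\lambda^j+\lambda^{n-1-j}$. Therefore
\begin{equation}\label{e.Dn}
D_n(I)\le\Big(\max_{j<n}\delta_j\Big)^{\alpha/2}\sum_{j<n}\delta_j^{\alpha/2}
\le C(\eta)\Big(\max_{j<n}\delta_j\Big)^{\alpha/2}\le C(\eta)\rho^{\alpha/2}.
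\end{equation}

\smallskip
\textbf{Case 1.} Suppose that $\max_{j\le n}\delta_j$ does not tend to $0$. Along a subsequence, choose $j\le n$ with $\delta_j$ bounded away from $0$. Then $j\to\infty$, so $\sigma_j\to0$. Also $\delta_j\le B\rho$. By \eqref{e.Dn}, any limit of the arcs $f^jI$ is as required.

\smallskip
\textbf{Case 2.} Suppose that $\max_{j\le n}\delta_j\to0$. Then $D_n(I)\to0$, and for large $m$ condition (2) holds for some $k$. Choose an expanding point $w\in\cW^u_1(f^nx)$, and put $x'=f^{k-n}w$. By (2), the point $x'$ is within $\eta\delta_k$ of $f^kx$, and each marked point $b$ of $f^kI$ is within $\eta\delta_k$ of its iterated partner $a\in\Lambda$. Put
\[ a'=[a,x']\in\Lambda,\qquad b'=\pi_{x'}(a). \]
For $b=f^kx$ this gives $b'=x'$.

Rescale a chart at $f^kx$ by $1/\delta_k$. Since the bundles are continuous and $\delta_k\to0$, the local leaves approach affine subspaces parallel to the bundles at $f^kx$. So for large $m$, both $d(b,b')$ and the stable distance from $a'$ to $b'$ are at most $C\eta\delta_k$, where $C$ depends only on the angles between the bundles. The points $b'$ thus mark a center arc $I'$ that starts at $x'$, has length at most $2\delta_k$, and has shape within $C\eta$ of that of $f^kI$.

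We claim that $|f^{j-k}I'|\le3e^{C_0}\delta_j$ for $k\le j\le n$ and large $m$. If this holds at all earlier times, then $D_{j-k}(I')\le(3e^{C_0})^\alpha D_n(I)$, which tends to $0$. As $f^{j-k}x'\in\cW^u_1(f^jx)$, the estimates \eqref{e.dist} and \eqref{e.udist} give
\[ |f^{j-k}I'|\le2e^{C_0+o(1)}\delta_j, \]
uniformly in $j$. The claim follows by induction.

Hence $D_{n-k}(I')\to0$, and $f^{n-k}I'$ is an arc starting at $w$ whose length tends to $0$. By Lemma \ref{l.grow}, a further iterate has length in $[\rho,B\rho]$, and for large $m$ its shape is within \eqref{e.error} of $P$. Its marked points are within $C\eta\delta_k$ of $\Lambda$, because stable distances only decrease. Since $\delta_k\to0$, any limit of these arcs is as required.
\end{proof}

\subsection{Adding a point to a shape}\label{ss.add}

\begin{lemma}\label{l.all}
If $\Lambda$ has a crossing, then every finite set $P\subset[0,1]$ containing $0$ and $1$ occurs.
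\end{lemma}
\begin{proof}
Take a crossing in $\Lambda$ and times $t_m$ at which the offset is positive and tends to $0$. Lemma \ref{l.magnify}, applied to the arcs of length $\Delta(t_m)$ starting at $x(t_m)$, shows that $\{0,1\}$ occurs.

Suppose that $P$ occurs, along arcs $I_m$ with initial points $x_m$, and let $r\in(0,1)\setminus P$. We show that $P\cup\{r\}$ occurs. Let $V,V',R,\kappa$ be as in Lemma \ref{l.robust}. Since $\Lambda$ is minimal, there is $R'$ such that each $\cW^u_{R'}(x_m)$ contains a point $p_m\in V$. Let $(x,y,\Delta)$ be the crossing given by that lemma for $p_m$ and a point of $V'\cap\Lambda$. It lies in $\Lambda$, and $x(t)\in\cW^u_{R+R'}(x_m)$.

Slide $I_m$ by unstable holonomy to a marked arc $I_m(t)$ starting at $x(t)$. Its marked points lie in $\Lambda$, and its length is continuous in $t$. By Lemma \ref{l.holonomy}, its length tends to $0$ and its shape tends to $P$, uniformly in $t$. For large $m$ the function $\Delta(t)-r|I_m(t)|$ changes sign, so it vanishes at some $t_m$. The point of $I_m(t_m)$ in position $r$ then lies in $\cW^s_R(y(t_m))$. Mark it, and apply Lemma \ref{l.magnify}.
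\end{proof}

\subsection{Proof of Theorem \ref{t.criterion}}

\begin{proof}[Proof of Proposition \ref{p.arc}]
Suppose first that $\Lambda$ is a union of stable leaves. For a crossing in $\Lambda$, the path $z(t)=\Phi_{\Delta(t)}(x(t))$ then lies in $\Lambda$. Let $t_0$ be the last zero of $\Delta$. For $t\ge t_0$ close to $t_0$, the point $\cW^u_\loc(z(t))\cap\cW^c_\loc(x(t_0))$ lies in $\Lambda$ and varies continuously. It equals $x(t_0)$ only when $t=t_0$, so it sweeps out a center arc.

Otherwise, the second alternative of Proposition \ref{p.dichotomy} holds. By Lemma \ref{l.all}, the set $\{0,1/N,\dots,1\}$ occurs for every $N$. Take a very short arc with nearly this shape, and slide it by unstable holonomy, a distance at most $1$, so that it starts at an expanding point. By Lemma \ref{l.holonomy}, we may assume that the gaps in its shape are at most $2/N$. Now apply Lemma \ref{l.grow} with $\rho=\rho_0$. By \eqref{e.dist}, we obtain an arc of length in $[\rho_0,B\rho_0]$ in which $\Lambda$ is $C/N$-dense, with $C$ independent of $N$. Any limit of these arcs lies in $\Lambda$.
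\end{proof}

\begin{proof}[Proof of Theorem \ref{t.criterion}]
Let $\Lambda$ be a minimal set. By Proposition \ref{p.periodic}, it has a crossing, and we may assume that it is invariant after replacing $f$ by an iterate. By Proposition \ref{p.arc}, it contains a center arc, and hence an open subset of a center unstable leaf. By Lemma \ref{l.interior}, it has nonempty interior. Its boundary is a compact union of unstable leaves that is smaller than $\Lambda$, so it is empty. Thus $\Lambda=M$.
\end{proof}

\section{Discretized Anosov flows}\label{s.daf}

A discretized Anosov flow is dynamically coherent. Its center leaves are the orbits of the flow, and $\cW^{cs}$ and $\cW^{cu}$ are the weak stable and weak unstable foliations; see \cite[Appendix G]{BFFP1} and \cite{Mar}. Moving points along lifted orbits defines a lift $\ft$ to the universal cover $\mt$. It commutes with deck transformations, and moves each point forward along its center leaf by a distance bounded away from $0$ and $\infty$. It is thus a good lift in the sense of \cite{BFFP2}.

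In \S\ref{ss.complete} and \S\ref{ss.B}, $f$ is a conservative discretized Anosov flow satisfying (i) or (ii) of Theorem \ref{t.B}. In case (ii) we may assume that the negatively curved manifold has dimension at least $3$, since surfaces fall under (i). All leaves are taken in $\mt$.

We use three standard properties of the lifted flows, which hold for geodesic flows and for all topological Anosov flows in dimension $3$ (see \cite{BM}). There are no closed orbits. Two orbits in a weak stable leaf are forward asymptotic in that leaf, and symmetrically for weak unstable leaves. A weak stable leaf and a weak unstable leaf meet in at most one orbit.

\subsection{Completeness}\label{ss.complete}

\begin{definition}
We say that $f$ is \emph{complete} if, in $\mt$, each stable leaf meets each center leaf of its center stable leaf exactly once, and likewise for unstable leaves in center unstable leaves.
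\end{definition}

\begin{lemma}\label{l.complete}
The discretized Anosov flow $f$ is complete.
\end{lemma}
\begin{proof}
Let $c$ be a center leaf in the center stable leaf of $x$. The points $\ft^nx$ run forward along an orbit, so they approach $c$ within that leaf. Hence the stable leaf of $\ft^nx$ meets $c=\ft^nc$ for large $n$, and the stable leaf of $x$ meets $c$.

Suppose that two distinct points lie on a common center leaf and a common stable leaf. The center arc between them lies in finitely many fundamental domains of $\ft$, so its iterates have bounded length. The stable distance between their endpoints tends to $0$, so by transversality their lengths are also bounded below. After applying deck transformations, a subsequence converges to a closed lifted orbit, which is impossible. The unstable case is symmetric.
\end{proof}

When $f$ is complete, the stable leaves in a center stable leaf are ordered by their intersections with a center leaf. As they are disjoint, this order does not depend on the center leaf.

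\subsection{Proof of Theorem \ref{t.B}}\label{ss.B}

\begin{lemma}\label{l.opposed}
There are a deck transformation $\gamma$, two $\gamma$-invariant center leaves $c_0,c_1$, and a nonempty open set $\mathcal U$ of center unstable leaves, such that:
\begin{enumerate}[label=\rm(\roman*)]
\item $\gamma$ translates $c_0$ backward and $c_1$ forward;
\item for each $U\in\mathcal U$ there is a path $L_t$ of center stable leaves, with $c_0\subset L_0$ and $c_1\subset L_1$, all of which meet both $U$ and $\gamma U$.
\end{enumerate}
\end{lemma}
\begin{proof}
In dimension $3$, the flow is not orbit equivalent to a suspension, because $\pi_1(M)$ is not virtually solvable. By the work of Barbot and Fenley \cite{Bar,Fen94,Fen98}, its orbit space then contains a lozenge that is invariant under a nontrivial deck transformation $\gamma$; see \cite{BM} for topological Anosov flows. We use only the following consequences. The two corners $c_0,c_1$ are orbits that $\gamma$ translates in opposite directions, and some weak unstable leaf meets both of their weak stable leaves $L_0,L_1$.

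Let $\mathcal U$ be the set of weak unstable leaves that meet both $L_0$ and $L_1$. It is open and $\gamma$-invariant. Each of its members meets all the leaves of an embedded arc from $L_0$ to $L_1$ in the weak stable leaf space. This arc is unique, since the leaf space is a simply connected $1$-manifold. This gives (ii).

For a geodesic flow, orbits are ordered pairs of distinct points of the sphere at infinity. Weak unstable leaves correspond to backward endpoints, and weak stable leaves to forward endpoints. Take any $\gamma\ne1$, and let $c_0,c_1$ be the two orientations of its axis. Let $\mathcal U$ correspond to the points $\xi$ not fixed by $\gamma$. The leaves $L_t$ are given by a path in the sphere that joins the two fixed points and avoids $\xi$ and $\gamma\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
Pass to an iterate that is a discretized Anosov flow. By Theorem \ref{t.criterion}, it suffices to find a crossing in a given $f$-invariant $u$-lamination $\Lambda$.

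The closure in $M$ of the union of the center unstable leaves that meet $\Lambda$ is $f$-invariant, and is a union of such leaves. By Lemma \ref{l.interior} it is open, so it is $M$. Hence the preimage of $\Lambda$ in $\mt$ contains an unstable leaf $\ell$ inside some $U\in\mathcal U$. By completeness we can define
\[ x(t)=\ell\cap L_t,\qquad y(t)=\gamma\ell\cap L_t, \]
and the stable leaf of $y(t)$ meets $U$ in a single point, of the form $\Phi_{\Delta(t)}(x(t))$. These intersections are unique and transverse. So they vary continuously, as does $\Delta$, and the stable distances are bounded.

The leaves $L_0$ and $L_1$ are $\gamma$-invariant, so $y(0)=\gamma x(0)$ and $y(1)=\gamma x(1)$. Since $\gamma$ translates $c_0$ backward, it lowers every stable leaf of $L_0$. Similarly, it raises every stable leaf of $L_1$. Therefore $\Delta(0)<0<\Delta(1)$, and the two paths project to a crossing in $\Lambda$.
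\end{proof}

\subsection{Proof of Theorem \ref{t.C}}
Since the strong foliations are not jointly integrable, there are short paths $x,y$ for $f_0$ that satisfy (i) of Definition \ref{d.crossing}, with $\Delta(0)=0\ne\Delta(1)$. The flow preserves $\cW^u$, so we may push the path $x$ along the flow for a small time with the sign of $\Delta(1)$. After reversing the parameter if necessary, this gives a crossing.

Let $V,V'$ be given by Lemma \ref{l.robust} with $\Lambda=M$. Every $f$ that is $C^1$-close to $f_0$ is dynamically coherent and preserves an orientation of its center, and the local leaves of its invariant foliations are close to those of $f_0$ \cite{HPS}. The proof of Lemma \ref{l.robust} involves only finitely many foliation boxes. So, after shrinking $V$ and $V'$, its conclusion holds for all such $f$.

The flow is transitive because it preserves volume. It is not a suspension with constant return time, as those have jointly integrable strong foliations. By Theorem \ref{t.plante} and compactness, every unstable disc of $f_0$ of some fixed radius meets both $V$ and $V'$. This also persists under $C^1$-small perturbations. Hence every $u$-lamination of $f$ has a crossing, and Theorem \ref{t.criterion} applies when $f$ is conservative. \qed

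\section{Ordered sheets and proof of Theorem \ref{t.A}}\label{s.sheets}

We use the classification due to Hammerlindl and Potrie.

\begin{theorem}[\cite{Ham,HP14,HP15}]\label{t.HP}
Let $f$ be a partially hyperbolic diffeomorphism of a closed $3$-manifold with virtually solvable fundamental group. Suppose that no periodic torus is tangent to $E^s\oplus E^c$ or to $E^c\oplus E^u$. After passing to an iterate and a finite cover, $f$ preserves orientations of the three bundles, is dynamically coherent and complete, and is of one of the following types.
\begin{enumerate}[label=\rm(\arabic*)]
\item $M=\T^3$, the linear part $A$ of $f$ is hyperbolic with three real eigenvalues of distinct moduli, and $f$ is leaf conjugate to $A$.
\item $M$ is $\T^3$ or a nilmanifold, and $f$ is leaf conjugate to an automorphism that fibers over an Anosov automorphism of $\T^2$, with circles as center leaves.
\item $f$ is a discretized Anosov flow, and the flow is orbit equivalent to a suspension.
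\end{enumerate}
\end{theorem}

The leaf conjugacies are homeomorphisms homotopic to the identity, which carry $\cW^{cs}$, $\cW^{cu}$ and $\cW^c$ to the foliations of the model.

A periodic torus as in the theorem would be an attractor or a repeller, so the theorem applies to conservative diffeomorphisms. Accessibility passes to connected finite covers. Indeed, each accessibility class in the cover is $\sigma$-compact and projects onto $M$, so it has interior by Baire's theorem. It is therefore open, and by connectedness there is only one class.

We may thus assume that $f$ is accessible and of one of the three types. By Theorem \ref{t.criterion}, it suffices to rule out an $f$-invariant $u$-lamination with no crossing. For the rest of this section, we suppose that $\Lambda$ is one.

\subsection{The order on sheets}
In all three types, each center stable leaf in $\mt$ meets each center unstable leaf in exactly one center leaf. Given an unstable leaf $\ell\subset\mt$, its \emph{sheet} $\Sigma(\ell)$ is the union of the stable leaves that meet $\ell$.

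By completeness, a sheet meets each center stable leaf in one stable leaf, and each center leaf in one point. By transversality, this point depends continuously on $\ell$ and on the center leaf. We write $\Sigma\le\Sigma'$ if this inequality holds in every oriented center leaf. Distinct sheets may intersect.

Let $\mathcal S$ be the set of sheets of the unstable leaves that project into $\Lambda$. Deck transformations and lifts of $f$ act on $\mathcal S$ and preserve $\le$.

\begin{lemma}\label{l.order}
The set $\mathcal S$ is totally ordered.
\end{lemma}
\begin{proof}
Within a center stable leaf, two sheets compare in the same way along every center leaf. So if $\Sigma(\ell)$ and $\Sigma(\ell')$ are incomparable, there are center stable leaves $L_0,L_1$ such that $\Sigma(\ell')$ is strictly below $\Sigma(\ell)$ in $L_0$ and strictly above it in $L_1$. Join them by a path of leaves $L_t$. Then $x(t)=\ell\cap L_t$ and $y(t)=\ell'\cap L_t$ project to a crossing in $\Lambda$.
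\end{proof}

Fix a sheet $\Sigma=\Sigma(\ell)\in\mathcal S$.

\subsection{Skew products and suspensions}
Suppose that $f$ is of type (2) or (3). We will contradict the following result.

\begin{theorem}[\cite{BW,HHU}]\label{t.K}
An accessible conservative partially hyperbolic diffeomorphism with one-dimensional center has the Kolmogorov property. In particular, its measurable eigenfunctions are constant almost everywhere.
\end{theorem}

Let $\ft$ be a lift of $f$, taken to be the good lift in type (3). The group $\Gamma$ generated by $\pi_1(M)$ and $\ft$ is solvable. It has a central element $z$ that translates every center leaf forward: the class of the circle fiber in type (2), and $\ft$ in type (3).

By Lemma \ref{l.order}, for each $\gamma\in\Gamma$ there is a largest integer $n(\gamma)$ with $z^{n(\gamma)}\Sigma\le\gamma\Sigma$, and then $\gamma\Sigma\le z^{n(\gamma)+1}\Sigma$. Since $z$ is central,
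\[ |n(\gamma\gamma')-n(\gamma)-n(\gamma')|\le2. \]
So $\rot(\gamma)=\lim n(\gamma^k)/k$ is a homogeneous quasimorphism, with $|\rot-n|\le2$ and $\rot(z)=1$. As $\Gamma$ is amenable, $\rot$ is a homomorphism. For $x\in\mt$, define
\[ \theta(x)=\sup\{\rot(\gamma):\gamma\in\Gamma,\ \gamma\Sigma\text{ passes strictly below }x\}. \]
If $x$ lies strictly between $z^{-N}\Sigma$ and $z^N\Sigma$, then $-N\le\theta(x)\le N+2$, again by Lemma \ref{l.order}. Thus $\theta$ is locally bounded. It is lower semicontinuous, and
\begin{equation}\label{e.equiv}
\theta(\gamma x)=\theta(x)+\rot(\gamma)\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

Suppose that $\rot$ vanishes on $\pi_1(M)$. Then $\theta$ is bounded, and \eqref{e.equiv} contradicts $\rot(z)=1$. So $\rot$ restricts to a nonzero class in $H^1(M;\R)$. This class is $f$-invariant, since $\rot$ is invariant under conjugation by $\ft$. In types (2) and (3), the $f$-invariant classes form a rational subspace of dimension at most one. Hence $\rot(\pi_1(M))=a\ZZ$ for some $a>0$.

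Let $M_2$ be the double cover corresponding to $\pi_1(M)\cap\rot^{-1}(2a\ZZ)$. The map $\ft$ descends to an accessible conservative diffeomorphism of $M_2$. By \eqref{e.equiv}, the function $e^{i\pi\theta/a}$ descends to an eigenfunction of this diffeomorphism. It changes sign under the deck involution, so it is not almost everywhere constant. This contradicts Theorem \ref{t.K}.

\subsection{Diffeomorphisms derived from Anosov}\label{ss.DA}
Suppose that $f$ is of type (1). Use the leaf conjugacy to identify $\mt$ with $\R^3$, and take linear coordinates $(\xi,\eta,\zeta)$ dual to an eigenbasis of $A$. We arrange that the center unstable leaves are the planes $\xi=\mathrm{const}$, that the center stable leaves are the planes $\eta=\mathrm{const}$, and that $\zeta$ increases along center leaves. Deck transformations are the translations by $\ZZ^3$, a lift $\ft$ satisfies $\ft(x+g)=\ft(x)+Ag$, and sheets are graphs of continuous functions of $(\xi,\eta)$.

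The characteristic polynomial of $A$ is irreducible, so each half-line in an eigendirection is dense in $\T^3$. This has two consequences.
\begin{enumerate}[label=(\alph*)]
\item There are $g\in\ZZ^3$ with $\zeta(g)$ arbitrarily large, and with $\xi(g),\eta(g)\in[-1,1]$ of any prescribed signs. Over any given center leaf, the sheets $\Sigma+g$ are then arbitrarily high, and the sheets $\Sigma-g$ arbitrarily low.
\item The pairs $(\xi(g),\zeta(g))$, $g\in\ZZ^3$, are dense in $\R^2$.
\end{enumerate}

\begin{lemma}\label{l.birkhoff}
If $g,g'\in\ZZ^3$ and $\zeta(g)<\zeta(g')$, then $\Sigma+g\le\Sigma+g'$.
\end{lemma}
\begin{proof}
The set $Q=\{g\in\ZZ^3:\Sigma+g\ge\Sigma\}$ is a semigroup. By Lemma \ref{l.order}, $Q\cup-Q=\ZZ^3$, and $Q$ contains every $g$ that has a positive multiple in $Q$. By (a), $Q\ne\ZZ^3$. So $0$ is not interior to the convex hull of $Q$, and some linear form $\omega\ne0$ is nonnegative on $Q$. It follows that $g\in Q$ whenever $\omega(g)>0$. We must show that $\omega$ is a positive multiple of $\zeta$.

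Let $Q^+$ be the set of $g\in\ZZ^3$ such that $\Sigma'+ng\to+\infty$ pointwise as $n\to\infty$, for every $\Sigma'\in\mathcal S$. Since $\ft$ preserves $\mathcal S$, we have $AQ^+=Q^+$. Also $Q^+\subset Q$.

Suppose that $\omega(g)>0$. For every $g_0\in\ZZ^3$ we have $\Sigma+ng\ge\Sigma+g_0$ once $n$ is large, so $\Sigma+ng\to+\infty$ by (a). By (a) and Lemma \ref{l.order}, every sheet of $\mathcal S$ lies above an integer translate of $\Sigma$. Hence $g\in Q^+$, and so $\omega(Ag)\ge0$.

As this holds for every $g\in\ZZ^3$ with $\omega(g)>0$, the form $\omega\circ A$ is a multiple of $\omega$. So $\omega$ is a multiple of $\xi$, $\eta$ or $\zeta$. The elements given by (a) lie in $Q$ when $\zeta(g)$ is large. This excludes the multiples of $\xi$ and $\eta$, and the negative multiples of $\zeta$.
\end{proof}

Let $G=\{g\in\ZZ^3:\zeta(g)<0\}$. For $a\in\R$, consider the unstable leaves in the plane $\xi=a$ that are limits of leaves $\ell+g$ with $g\in G$. They form a closed set $\mathcal L_a$, and lie weakly below $\Sigma$ by Lemma \ref{l.birkhoff}.

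Given $g\in G$, use (b) to choose $g_m\in G$ with $\zeta(g_m)>\zeta(g)$ such that the $\xi$-coordinate of $\ell+g_m$ tends to $a$. These leaves lie between $\Sigma+g$ and $\Sigma$, so a subsequence converges to a leaf of $\mathcal L_a$ that is weakly above $\Sigma+g$. In particular $\mathcal L_a$ is nonempty, and has a highest leaf $\ell_a$. Since $\ell_a$ meets every center stable leaf, we obtain
\[ \Sigma(\ell+g)\le\Sigma(\ell_a)\qquad\text{for all }g\in G\text{ and }a\in\R. \]
Letting $\ell+g$ converge to $\ell_b$ gives $\Sigma(\ell_b)\le\Sigma(\ell_a)$ for all $a$ and $b$. So all the sheets $\Sigma(\ell_a)$ are equal.

This common sheet is the union of the leaves $\ell_a$. It is therefore saturated by both strong foliations. Its projection to $M$ is a nonempty meager set saturated by both, which contradicts accessibility. Theorem \ref{t.A} is proved. \qed

\appendix
\section{Short center arcs}

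We prove two standard facts used in \S\ref{s.criterion}.

\begin{lemma}\label{l.domination}
Let $I$ be a center arc, and consider finitely many pairs $(a,b)$ with $b\in I$ and $a\in\cW^s(b)$. Let $\sigma_j$ be the largest stable distance between $f^ja$ and $f^jb$. Then $\inf_{j\ge0}\sigma_j/|f^jI|=0$.
\end{lemma}
\begin{proof}
If the infimum is positive, then $|f^jI|\to0$. So the iterates of $I$ and of the stable paths lie in sets whose diameter tends to $0$. By domination and continuity, the ratio $\sigma_j/|f^jI|$ is then eventually multiplied by at most $\sqrt\lambda$ at each step. This is a contradiction.
\end{proof}

The next lemma is a form of the $C^1$ regularity of strong holonomies between center leaves \cite{PSW}.

\begin{lemma}\label{l.holonomy}
Fix $R>0$. Let $x'\in\cW^u_R(x)$, let $I$ be a short center arc starting at $x$, and let $I'$ be its image under unstable holonomy, starting at $x'$. As $|I|\to0$, the quantity $\log(|I'|/|I|)$ converges, uniformly in $x$ and $x'$, to a bounded function of $(x,x')$. In particular, the change in the shape of a marked arc tends to $0$ with its length.
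\end{lemma}
\begin{proof}
Replacing $f$ by $f^{-1}$, we may consider stable holonomy instead. Let $m_j=\max\{|f^jI|,|f^jI'|\}$, and let $\sigma_j$ be the larger stable distance between corresponding endpoints of $f^jI$ and $f^jI'$. By continuity of the foliations, $m_0\to0$ uniformly as $|I|\to0$, and $\sigma_j\le(R+1)\lambda^j$ when $I$ is short.

Fix a small $\eta>0$, and let $n$ be the first time at which $\sigma_n\le\eta m_n$. It exists by Lemma \ref{l.domination}. For $j\le n$,
\[ m_j\le\min\{B^jm_0,\ B\eta^{-1}(R+1)\lambda^{j-1}\}. \]
So $\sum_{j\le n}m_j^\alpha\to0$ uniformly as $|I|\to0$.

The length of a short center arc is asymptotic to the distance between its endpoints. The triangle inequality therefore gives $|f^nI'|/|f^nI|=1+O(\eta)+o(1)$, and \eqref{e.dist} yields
\[ \log\frac{|I'|}{|I|}=S_n(x)-S_n(x')+O(\eta)+o(1). \]
The series $\sum_{j\ge0}\big(\varphi(f^jx)-\varphi(f^jx')\big)$ converges, and its sum is uniformly bounded. Its tail from $n$ onward is $O(\sigma_n^\alpha)=o(1)$. As $\eta$ is arbitrary, $\log(|I'|/|I|)$ converges uniformly to this sum. For the last assertion, apply this to each arc from $x$ to a marked point.
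\end{proof}

\end{document}
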